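# One linear condition makes every Rapoport–Zink local model flat

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a uniform scheme-theoretic moduli description of the flat local models of EL and PEL type, with $p$ odd in the PEL case. The ramification, the signature and the parahoric level are arbitrary. The description adds one linear condition on the top exterior power of the Hodge filtration. We deduce the Rapoport–Zink flatness conjecture in type C and Pappas's conjecture on wedge local models. We also disprove Smithling's conjecture on the strengthened spin condition.

## 1. Results

Fix a local EL or PEL datum [RZ96, Ch. 3], with $\mathbb Q_p$-vector space $V$, group $G$, cocharacter $\mu$ and lattice chain $\mathcal L$. An $R$-point of the naive local model $M^{\rm naive}$ is a compatible family of rank $d$ direct summands $\mathcal F_\Lambda\subset\Lambda\otimes R$, for $\Lambda\in\mathcal L$, satisfying the Kottwitz determinant condition.

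Let $X\subset \mathrm{Gr}(d,V)$ be the $G^\circ$-orbit of the subspace defined by $\mu$, and let $E$ be its field of definition. It is the generic fibre of $M^{\rm naive}$, or one component of it in type D. Let $M^{\rm loc}$ be the closure of $X$ in $M^{\rm naive}_{O_E}$. Since Pappas found that $M^{\rm naive}$ need not be flat [Pa00], a basic problem has been to describe the functor that $M^{\rm loc}$ represents.

Let $W\subset\bigwedge^d V_E$ be the linear span of $X$. It is an irreducible representation of $G^\circ$, listed explicitly in §2. Put $W_\Lambda=W\cap\bigwedge^d(\Lambda\otimes O_E)$.

**Definition.** Let $M^{\rm Car}\subset M^{\rm naive}_{O_E}$ be the closed subscheme defined by the *Cartan condition*
$$\textstyle\bigwedge^d\mathcal F_\Lambda\subset W_\Lambda\otimes R\qquad\text{for all }\Lambda\in\mathcal L .$$

**Theorem A.** *For every EL datum, and for every PEL datum with $p$ odd, $M^{\rm Car}=M^{\rm loc}$. Thus $M^{\rm Car}$ is flat. Its special fibre is reduced.*

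If $G$ is connected, $W_\Lambda$ is stable under the automorphism group scheme of $\mathcal L$. The Cartan condition can then be imposed on the Hodge filtrations of a chain of abelian schemes, using any local trivialisation of de Rham homology as in [Sm15, §5]. By the local model diagram, the resulting moduli space is flat. The same applies in type D after reducing the de Rham torsor to the closure of $G^\circ$.

**Theorem B.** *Let $p$ be any prime and $F/\mathbb Q_p$ any finite extension. The naive local model for $\mathrm{Res}_{F/\mathbb Q_p}\mathrm{GSp}_{2g}$ is flat at every parahoric level. For odd $p$, the same holds for every PEL datum of type C.*

**Theorem C.** *Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, with $p$ odd. Consider the unitary local models of signature $(r,s)$, where $r\ge s$ and $n=r+s$.*

1. *At self-dual level, the wedge local model is flat.*
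2. *Suppose $n$ and $s$ are even and $2\le s\le r-4$. At $\pi$-modular level, the strengthened spin local model is not flat.*

### Previous results

The geometry of $M^{\rm loc}$ is well understood [PR05, PZ13, Zh14, Le16]. Moduli descriptions were obtained case by case.

* **Unramified types A and C.** Görtz proved that $M^{\rm naive}$ is flat [Go01, Go03].
* **Ramified Weil restrictions.** For $\mathrm{GL}_n$, see [PR03, Go05, MWY21]. For $\mathrm{GSp}_{2g}$, Görtz proved topological flatness and conjectured Theorem B ([Go05, §6], [PRS13, Conj. 2.5.4]). The Hilbert modular case goes back to [DP94].
* **Ramified unitary groups.** Smithling conjectured that his strengthened spin condition always gives a flat model [Sm15]. Luo proved this in signature $(n-1,1)$ [Lu25]. Theorem C(2) disproves it, starting in signature $(6,2)$, and Theorem A supplies the correct condition.
* **Pappas's conjecture.** This is Theorem C(1) [Pa00]. Luo recently proved it when $r>s$ and $p\ge 2s-1$ [Lu26]. He also mentions there an unpublished approach through invariant theory.
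* **Even orthogonal groups.** Yang [Ya25] and Yang–Zachos–Zhao [YZZ26] proved the Pappas–Rapoport spin conjecture [PR09]. In that setting the spin condition is exactly the Cartan condition.
* **General groups.** Lourenço–Richarz–Viehmann–Wedhorn give a uniform description of local models as v-sheaves [LRVW26]. It yields topological flatness and leaves the scheme structure open.

We do not treat ramified unitary or orthogonal factors at $p=2$.

### Method

Ramanathan showed that Schubert varieties are defined by linear equations with respect to a *complete* linear system [Ra87]. Our main step, Proposition 3.1, is that the ordinary Plücker coordinates form a complete linear system on the affine flag varieties that occur here, in characteristic $p$. Zhu's coherence theorem then identifies the linear equations with the Cartan condition. Linear equations for affine Schubert varieties of type A were studied in [KLMW07]. The reduction to one lattice at a time is due to Görtz [Go01].

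## 2. Preliminaries

### 2.1. Four basic cases

Let $F_0$ be a complete discretely valued field of characteristic $0$, with algebraically closed residue field $k$ of characteristic $p$. Let $F/F_0$ have degree $e$, and let $\pi$ be a uniformizer of $F$ with minimal polynomial $Q$. Let $O$ be the ring of integers of a sufficiently large finite extension of $F_0$.

Take $V=F^n$ with a periodic chain $\mathcal L$ of $O_F$-lattices, in one of the following cases.

| Case | Form $h$ on $V$ | $X_\varphi$ | $W_\varphi$ |
|---|---|---|---|
| A | none | Grassmannian | $\bigwedge^{r_\varphi}$ |
| C | alternating | Lagrangian Grassmannian | primitive part of $\bigwedge^{n/2}$ |
| D | symmetric, $n$ even | one family of Lagrangians | one eigenspace of the Hodge star on $\bigwedge^{n/2}$ |
| U | hermitian, $\bar\pi=-\pi$ | Grassmannian | primitive part of $\bigwedge^{r_\varphi}\otimes\bigwedge^{s_\varphi}$ |

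Here $X=\prod X_\varphi$ and $W=\bigotimes W_\varphi$. The index $\varphi$ runs over the $F_0$-embeddings of $F$, or of the fixed field of the involution in case U. In cases D and U we assume that $p$ is odd.

In cases C, D and U the chain is self-dual. The form $\psi=\mathrm{tr}_{F/F_0}(h/Q'(\pi))$ identifies the $h$-dual $\Lambda^\vee$ with the $O_{F_0}$-dual of $\Lambda$.

A point of $M^{\rm naive}$ is a family of $\pi$-stable summands $\mathcal F_\Lambda\subset\Lambda\otimes_{O_{F_0}}R$, compatible with inclusions and periodicity. One requires $\mathcal F_{\Lambda^\vee}=\mathcal F_\Lambda^\perp$ when there is a form. One also requires that $\pi$ have the same characteristic polynomial on $\mathcal F_\Lambda$ as at the points of $X$.

After extension of scalars and Morita equivalence, every naive local model in Theorem A is a product of these ([RZ96, appendix to Ch. 3], [PRS13, §2]). Each original pair $(\Lambda,\mathcal F_\Lambda)$ becomes a direct sum of pairs from the basic cases. The original $W$ lies in the tensor product of their spaces $W$. Hence the original Cartan condition implies the Cartan condition in each factor.

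Since $M^{\rm loc}\subset M^{\rm Car}$ always holds, it suffices to treat the four basic cases over $O$. If $X$ is a point, $W$ is a line and Theorem A is clear, so we exclude this case.

**Lemma 2.1.** *If $M^{\rm loc}\subset M\subset M^{\rm naive}$ are closed subschemes and $M_k=M^{\rm loc}_k$, then $M=M^{\rm loc}$.*

*Proof.* Let $\mathcal I$ be the ideal of $M^{\rm loc}$ in $M$. Flatness of $M^{\rm loc}$ gives $\mathcal I\otimes k=0$. By Nakayama's lemma and properness, $\mathcal I=0$. ∎

### 2.2. The special fibre

Choose a basis adapted to $\mathcal L$. When there is a form, take a Witt basis whose nonzero Gram entries are of the form $\pm\pi^a$. Replacing $\pi$ by $t$ gives a space $V^\flat$ over $k((t))$, with a form and a chain $\mathcal L^\flat$, such that $\Lambda\otimes k=\Lambda^\flat/t^e\Lambda^\flat$.

An $R$-point of $M_k^{\rm naive}$ is then a chain of $R[[t]]$-lattices
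$$t^e\Lambda^\flat_R\subset L_\Lambda\subset\Lambda^\flat_R,\qquad L_{\Lambda^\vee}=t^eL_\Lambda^\vee,$$
such that $t$ has characteristic polynomial $z^d$ on $L_\Lambda/t^e\Lambda_R^\flat$.

Let $G^{\rm sc}$ be the group SL, Sp, Spin or SU of $V^\flat$. The $LG^{\rm sc}$-orbit of $\mathcal L^\flat$ is a partial affine flag variety, embedded in the ind-scheme of lattice chains. We use the term *flag variety* also for its translates by similitudes (by $\mathrm{GL}(V^\flat)$ in case A). Fix an Iwahori subgroup stabilising $\mathcal L^\flat$. A *Schubert variety* is the reduced closure of one of its orbits.

Let $\mu_\varphi$ be the dominant coweight belonging to $X_\varphi$. Let $\bar\mu$ be the image of $\sum\mu_\varphi$ in the inertia coinvariants of the coweight lattice. The *admissible locus* $\mathcal A_{\mathcal L}$ is the reduced union of the closures of the parahoric orbits of the points $t^{w\bar\mu}\mathcal L^\flat$, for $w$ in the relative Weyl group. It lies in a single flag variety, which we call $\mathrm{Fl}_{\mathcal L}$. We write $\mathcal A_\Lambda\subset \mathrm{Fl}_\Lambda$ for the same objects attached to the subchain generated by $\Lambda$ and, if there is a form, $\Lambda^\vee$.

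We have the standard inclusion
$$\mathcal A_{\mathcal L}\subset M_k^{\rm loc}.\tag{1}$$
Indeed, the torus-fixed point $(w\mu_\varphi)_\varphi$ of $X$ specialises to $t^{w\bar\mu}\mathcal L^\flat$. On each basis line it is given by a monic divisor of $Q(t)$, which reduces to a power of $t$. An anisotropic plane in case D is treated as a line over $F(\sqrt\pi)$. Finally, $M^{\rm loc}_k$ is closed and stable under the parahoric.

**Lemma 2.2.** *Let $R$ be an Artin local $k$-algebra with residue field $k$. Then $M^{\rm Car}(R)\subset \mathrm{Fl}_{\mathcal L}(R)$.*

*Proof.* We use the normal form for lattice chains ([RZ96, Thms. 3.11, 3.16], [PR08, §4]); for alternating forms it holds for every $p$. It writes the given point as $g\mathcal L^\flat$ with $g\in \mathrm{GL}_n(R((t)))$. When there is a form, $g$ is a similitude with multiplier $t^e$.

Let $g_0$ be the reduction of $g$ modulo $\mathfrak m_R$, and put $g_1=g_0^{-1}g$. Then $g_1\equiv1$, and $g_1$ is an isometry. In case C it lies in $G^{\rm sc}$. In case D it lifts to $G^{\rm sc}$, because $\mathrm{Spin}\to \mathrm O$ is étale.

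In cases A and U, $\det g$ generates the Fitting ideal of $\Lambda^\flat_R/L_\Lambda$. By the Kottwitz condition this ideal is generated by a power of $t$. So $\delta=\det g_1$ lies in $R[[t]]^\times$ and $\delta\equiv 1$. Multiplying $g_1$ on the right by a diagonal element stabilising the chain, we can arrange $\delta=1$. In case U, use the scalar $\delta^{-1/2}$ on one hyperbolic plane.

Thus the point lies in the flag variety through its reduction. It remains to show that $M^{\rm Car}(k)$ lies in one orbit of $G^{\rm sc}$. This is clear in cases A and C.

In case D, the isometry group modulo the image of Spin is $(\mathbb Z/2)^2$. It is generated by reflections in vectors whose norms have even and odd valuation. In case U, the isometry group modulo SU and the parahoric is $\mathbb Z/2$, generated by a reflection. To each of these generators corresponds a subquotient of the chain carrying a nondegenerate symmetric form over $k$.

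If that subquotient is nonzero, the generator can be chosen to stabilise the chain. If it is zero, some $\Lambda\otimes O$ carries a perfect symmetric form for which $\mathcal F_\Lambda$ is Lagrangian. That generator, and no other, then interchanges the two families of Lagrangians. So the orbit of a $k$-point is determined by the families of these $\mathcal F_\Lambda$.

Since $X$ is connected, $W_\Lambda$ lies in one eigenspace of the Hodge star. As $p$ is odd, the Cartan condition determines the family. ∎

### 2.3. Results we use

Let $P,P'$ be standard parahorics. Let $Y\subset LG^{\rm sc}/P$ and $Y'\subset LG^{\rm sc}/P'$ be Schubert varieties, with $Y'$ stable under $P$. Their *twisted product* is
$$Y\tilde\times Y'=\{(gP,gy'):gP\in Y,\ y'\in Y'\}\subset LG^{\rm sc}/P\times LG^{\rm sc}/P'.$$

**(F1) Frobenius splitting** ([Ma88], [Fa03], [PR08, §§6–9]). A flag variety is the colimit of its Schubert varieties, and these are normal. Demazure varieties are Frobenius split compatibly with the subvarieties given by subwords.

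A twisted product is therefore normal, and it is the birational image of a Demazure variety. So it is split compatibly with all twisted products inside it. By [BK05, §1.2], intersections of reduced unions of Schubert varieties are reduced. Moreover, sections of an ample bundle on such a union extend to any Schubert variety containing it. Both statements also hold for twisted products.

**(F2) Borel–Weil** ([Ma88], [PR08, §§9–10]). For an ample bundle $\mathcal M$, the space $\varinjlim_Y H^0(Y,\mathcal M)^*$ has the same character as the corresponding irreducible integrable module in characteristic $0$.

**(F3) Coherence** [Zh14, Thm. 1]. If $\mathcal M$ is ample of central charge $c$ on $\mathrm{Fl}_\Lambda$, then
$$h^0(\mathcal A_\Lambda,\mathcal M)=\prod_\varphi h^0(X_\varphi,\mathcal O(c)).$$
For $\mathrm{Spin}_4$, apply the theorem to the underlying $\mathrm{SL}_2$ factors.

**(F4) Vertexwise admissibility** [HH17]. A $k$-point of $\mathrm{Fl}_{\mathcal L}$ lies in $\mathcal A_{\mathcal L}$ if its image in each $\mathrm{Fl}_\Lambda$ lies in $\mathcal A_\Lambda$.

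## 3. Proof of Theorem A

The lattices $L_\Lambda$ in a Schubert variety $Y\subset \mathrm{Fl}_\Lambda$ lie between two fixed lattices $L_-\subset L_+$. So $Y$ embeds in a Grassmannian of $L_+/L_-$. Let $\mathcal D$ be the restriction of $\mathcal O(1)$.

A *Plücker section* of $\mathcal D$ is the restriction of a linear form in the Plücker coordinates. This notion does not depend on $L_\pm$. It is preserved by translations and by $L\mapsto L^\vee$.

**Proposition 3.1.** *Every section of $\mathcal D$ on a Schubert variety in $\mathrm{Fl}_\Lambda$ is a Plücker section.*

We prove this in §§4–5. Assume it for the rest of this section.

**Lemma 3.2.** *The linear span of $\mathcal A_\Lambda$ in $\bigwedge^d(\Lambda\otimes k)$ is $W_\Lambda\otimes k$.*

*Proof.* By (1), the span is contained in $W_\Lambda\otimes k$. By Proposition 3.1 and (F1), its dimension is $h^0(\mathcal A_\Lambda,\mathcal D)$.

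The central charge $c$ of $\mathcal D$ can be computed at a generic point of the Beilinson–Drinfeld Grassmannian [Zh14, §4]. It is therefore the Dynkin index of $V^\flat$. This is $1$ in cases A and C, and $2$ in cases D and U. In each case $\mathcal O(c)$ is the bundle induced on $X_\varphi$ by the Plücker embedding of $X$. So (F3) and the Borel–Weil theorem give
$$h^0(\mathcal A_\Lambda,\mathcal D)=\dim W.\tag{2}$$
This proves the lemma. Note that (2) does not depend on Proposition 3.1. ∎

The next proof is Ramanathan's diagonal argument.

**Lemma 3.3.** *Let $Y$ be a Schubert variety containing $\mathcal A_\Lambda$. The ideal sheaf $\mathcal I$ of $\mathcal A_\Lambda$ in $Y$ is generated by the Plücker sections vanishing on $\mathcal A_\Lambda$.*

*Proof.* Choose $Y'$ with $Y\times Y\subset Y\tilde\times Y'$. The diagonal of $Y$ is the twisted product of $Y$ with a point. It meets $\mathcal A_\Lambda\tilde\times Y'$ in the diagonal of $\mathcal A_\Lambda$.

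Let $f\in H^0(Y,\mathcal I\otimes\mathcal D^{m+1})$ with $m\ge1$. Then $f$ on the diagonal and $0$ on $\mathcal A_\Lambda\tilde\times Y'$ glue to a section of $\mathcal D\boxtimes\mathcal D^m$ on the union. By (F1), this section extends to $Y\tilde\times Y'$.

Its restriction to $Y\times Y$ vanishes on $\mathcal A_\Lambda\times Y$. By the Künneth formula, $f=\sum s_if_i$ with $s_i\in H^0(Y,\mathcal I\otimes\mathcal D)$. The $s_i$ are Plücker sections by Proposition 3.1. For large $m$, the sections $f$ generate $\mathcal I\otimes\mathcal D^{m+1}$. ∎

*Proof of Theorem A.* Let $R$ be as in Lemma 2.2, and let $x\in M^{\rm Car}(R)$. Then $x\in \mathrm{Fl}_{\mathcal L}(R)$. By (F1), its image $x_\Lambda\in\mathrm{Fl}_\Lambda(R)$ lies in a Schubert variety containing $\mathcal A_\Lambda$.

By Lemma 3.2 and the Cartan condition, every Plücker section vanishing on $\mathcal A_\Lambda$ vanishes at $x_\Lambda$. By Lemma 3.3, $x_\Lambda\in\mathcal A_\Lambda(R)$.

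The maps $\mathrm{Fl}_{\mathcal L}\to \mathrm{Fl}_\Lambda$ are smooth and proper. So the preimages of the $\mathcal A_\Lambda$ are reduced unions of Schubert varieties. Their intersection is reduced by (F1), and it equals $\mathcal A_{\mathcal L}$ by (F4). Hence $x\in\mathcal A_{\mathcal L}(R)$.

Since $R$ was arbitrary, (1) gives
$$M^{\rm Car}_k\subset\mathcal A_{\mathcal L}\subset M^{\rm loc}_k\subset M_k^{\rm Car}.$$
Now apply Lemma 2.1. ∎

## 4. Proposition 3.1 in cases A, D and U

In this section all lattices lie in $V^\flat$. After a translation, $\mathrm{Fl}_\Lambda$ is the orbit of $\Lambda$.

### 4.1. Spinor coordinates

In cases D and U, let $b(x,y)$ be the constant term of $h(x,y)$. This is a symmetric $k$-bilinear form, and $L^\perp=tL^\vee$ for each lattice $L$. Replacing $\Lambda$ by some $t^a\Lambda$ or $t^a\Lambda^\vee$, we may assume
$$\Lambda\subset\Lambda^\perp\subset t^{-1}\Lambda .$$

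For a small isotropic lattice $L_-$, put $\Omega=L_-^\perp/L_-$. Let $\Sigma_\Omega$ be a simple module for the Clifford algebra $\mathrm{Cl}(\Omega)$. For an isotropic $L\supset L_-$, write $\Sigma_\Omega^L$ for the subspace killed by $L$. We use the following standard facts [Ch54].

* The space $\Sigma^L_\Omega$ is a simple $\mathrm{Cl}(L^\perp/L)$-module, so its dimension is a power of $2$.
* It is spanned by the lines $\Sigma_\Omega^I$, where $I\supset L$ runs over the maximal isotropic subspaces.
* A generator $\omega$ of $\bigwedge^{\rm top}(L/L_-)\subset \mathrm{Cl}(\Omega)$ induces an isomorphism $\Sigma_\Omega/L\Sigma_\Omega\to\Sigma_\Omega^L$.

Let $\Sigma$ be the union of the $\Sigma_\Omega$ as $L_-$ shrinks. The maximal isotropic lattices $I$ form one or two flag varieties, as in the proof of Lemma 2.2. Call their union $\mathrm{Fl}_0$. The map $I\mapsto\Sigma^I$ embeds it in $\mathbb P(\Sigma)$. Let $\mathcal P$ be the restriction of $\mathcal O(1)$.

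In case A, let $\Sigma$ be the semi-infinite wedge space of $V^\flat$, and put $\mathrm{Fl}_0=\mathrm{Fl}_\Lambda$ and $\mathcal P=\mathcal D$.

**Lemma 4.1.** *Every section of $\mathcal P$ on a Schubert variety in $\mathrm{Fl}_0$ comes from a linear form on $\Sigma$.*

*Proof.* Fix one component of $\mathrm{Fl}_0$, and let $\Sigma_0$ be the corresponding summand of $\Sigma$. In case A this is the part of fixed charge. Otherwise it is a half-spin module if $I=I^\perp$, and all of $\Sigma$ if not. Put $D=\varinjlim_Y H^0(Y,\mathcal P)^*$, and grade everything by loop rotation. The transition maps are injective by (F1), so we must show that $D\to\Sigma_0$ is injective.

Our basis gives a decomposition $\Sigma=\Phi^{\otimes m}\otimes\Phi'$. Here $\Phi$ is the semi-infinite wedge space of $k((t))$. There is one copy for each basis line in case A, and one for each hyperbolic plane otherwise. The factor $\Phi'$ is the spin module of the anisotropic kernel. If nonzero, that kernel is $k((u))$, with $u=t$ in case U and $u^2=t$ in case D. On it, $b$ is proportional to the constant term of $x(u)y(-u)$.

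Let $\mathbb T$ be the following formal group of diagonal loops. On each basis line or hyperbolic plane it acts through an element $f\in1+t^{-1}R[t^{-1}]$ with $f-1$ nilpotent. On the anisotropic kernel it acts through such an $f(u)$ with $f(u)f(-u)=1$.

By the boson–fermion correspondence, the coordinates of $f\,t^ak[[t]]$ in $\Phi$ are the Schur functions in the coefficients of $f$ [SW85, §8]. The corresponding coordinates in $\Phi'$ are the Schur $Q$-functions, up to nonzero constants [Yo89]. Both families are linearly independent over $k$, the second because $p$ is odd [Mac95, I.3, III.8]. Hence the $\mathbb T$-orbits of the monomial lattices in our component span $\Sigma_0$.

Write $\mathbb T=\mathbb T'\times\mathbb A$, where $\mathbb T'$ lifts to $LG^{\rm sc}$ and $\mathbb A$ is as follows.

* In case D, $\mathbb A$ is trivial.
* In case A, it acts only on the first basis line.
* In case U, it consists of the scalars $f$ with $f\bar f=1$, acting on the first hyperbolic plane.

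By (F1), the $\mathbb T'$-orbits above lie in the image of $D$. So we obtain a graded surjection
$$\mathrm{Dist}(\mathbb A)\otimes D\longrightarrow\Sigma_0.\tag{3}$$

By (F2), all three graded dimensions are the same as in characteristic $0$. There, $\mathrm{Dist}(\mathbb A)$ has the graded dimension of the Fock module of the Heisenberg algebra of scalar loops; this module is trivial in case D. The Heisenberg algebra commutes with the affine Lie algebra of $G^{\rm sc}$. Under the two algebras, the highest weight vector generates inside $\Sigma_0$ the tensor product of the Fock module and the irreducible module $D$.

So in each degree the source of (3) has dimension at most that of the target. Thus (3) is bijective, and $D\to\Sigma_0$ is injective. ∎

This proves Proposition 3.1 in case A.

### 4.2. From spinors to Plücker coordinates

Consider case D or U. Let $Y\subset \mathrm{Fl}_\Lambda$ be a Schubert variety, and let $s\in H^0(Y,\mathcal D)$. For $L\in Y$, every maximal isotropic $I\supset L$ is a lattice, because $tL^\perp\subset L$. Choose $Y_0\subset \mathrm{Fl}_0$ containing all these $I$ and consisting of one Schubert variety in each component. Consider the reduced projective scheme
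$$\mathcal T=\{(L,I,I'):L\in \mathrm{Fl}_\Lambda,\ I\in Y_0,\ I'\in \mathrm{Fl}_0,\ L\subset I\cap I'\}.$$
By (F1), extend $s$ to a Schubert variety containing all the $L$ that occur in $\mathcal T$. Choose $Y_1\subset \mathrm{Fl}_0$, of the same kind as $Y_0$, containing all the $I'$ that occur. Take $L_-$ small enough for all these varieties.

For $\sigma\in\Sigma_\Omega^I$, $\sigma'\in(\Sigma_\Omega^*)^{I'}$ and $\omega$ as above, put
$$\tilde s=s(\omega)\,\langle\sigma',\omega^{-1}\sigma\rangle .$$
This does not depend on the choice of $\omega$. It defines a section of $\mathcal P\boxtimes\mathcal P$ on $\mathcal T$, which vanishes unless $I\cap I'=L$.

We claim that there is $A\in \mathrm{End}(\Sigma_\Omega)$ such that
$$\tilde s=\langle\sigma',A\sigma\rangle\quad\text{on }\mathcal T.\tag{4}$$
We construct one block of $A$ for each pair of components of $\mathrm{Fl}_0$. If $I\cap I'=L$ never holds over that pair, take the zero block.

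Otherwise, that part of $\mathcal T$ is a tower of two bundles of finite-dimensional flag varieties over a component of $Y_0$. The map $(L,I,I')\mapsto(I,I')$ is birational onto its image, with inverse given by $L=I\cap I'$. The image is a twisted product, so it is normal, and $\tilde s$ descends to it.

By (F1), the descended section extends to a twisted product containing the relevant component of $Y_0\times Y_1$. Restrict it to that component and apply the Künneth formula and Lemma 4.1. This gives the required block and proves (4).

Now let $L\in Y(k)$. The vectors $\sigma$ span $\Sigma_\Omega^L$, and the vectors $\sigma'$ span $(\Sigma_\Omega/L\Sigma_\Omega)^*$. By (4), the operator $\omega A$ acts on $\Sigma_\Omega^L$ as the scalar $s(\omega)$. Its image lies in $\Sigma^L_\Omega$. Hence
$$\mathrm{tr}(\omega A)=s(\omega)\dim\Sigma_\Omega^L.$$
The left side is linear in $\omega\in\bigwedge\Omega\cong \mathrm{Cl}(\Omega)$. The dimension is a power of $2$, so it is invertible in $k$. Since $Y$ is reduced, $s$ is a Plücker section. ∎

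## 5. Case C and Theorem B

Let $n=2g$, so that $d=ge$. Scaling and duality preserve both the Cartan condition and Plücker sections. So we may assume $\Lambda\subset\Lambda^\vee\subset\pi^{-1}\Lambda$. Let $Z$ be the special fibre of the naive model for the chain generated by $\Lambda$ and $\Lambda^\vee$. By Görtz [Go05], building on [HN02],
$$Z(k)=\mathcal A_\Lambda(k).\tag{5}$$

### 5.1. A commuting group

Give $(\Lambda\oplus\Lambda^\vee)\otimes O$ the split quadratic form $(u,u')\mapsto\psi(u,u')$. Its spin module is $\bigwedge(\Lambda\otimes O)$. The line $\bigwedge^d\mathcal F$ is the pure spinor line of $\mathcal F\oplus\mathcal F^\perp$.

Let $H$ be the group scheme with
$$H(R)=\{(a,b,c,a')\in(O_F\otimes R)^4:aa'-\pi bc=1\}.$$
It is the Weil restriction of an Iwahori group scheme of $\mathrm{SL}_2$. It acts by the isometries
$$(u,u')\mapsto(au+b\pi u',\ cu+a'u').$$

Decompose $\Lambda$ into $g'$ planes on which $h$ is perfect and $g''$ planes on which $\pi^{-1}h$ is perfect. Let $N'$ and $N''$ be two copies of $(O[t]/Q)^2$. Give each the symplectic form equal to the coefficient of $t^{e-1}$ in the determinant.

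A plane of the first kind contributes $N'\oplus N'^*$ to the quadratic module. A plane of the second kind contributes $N''\oplus N''^*$. By uniqueness of the spin module,
$$\textstyle\bigwedge(\Lambda\otimes O)\cong S:=(\bigwedge N')^{\otimes g'}\otimes(\bigwedge N'')^{\otimes g''}.$$
The group $\Gamma=\mathrm{Sp}(N')\times \mathrm{Sp}(N'')$ acts on $S$. The action of $H$ on the quadratic module comes from the embedding
$$H\to\Gamma,\qquad(a,b,c,a')\mapsto\left(\begin{pmatrix}a&tb\\c&a'\end{pmatrix},\begin{pmatrix}a&b\\tc&a'\end{pmatrix}\right).$$
In this way $H$ acts on $S$.

**Lemma 5.1.** *We have $W_\Lambda\otimes k\subset S_k^H$. For every $k$-algebra $R$ and every $\mathcal F\in Z(R)$, we have $\bigwedge^d\mathcal F\subset S^H_k\otimes R$.*

*Proof.* The conditions defining the naive model make $\mathcal F\oplus\mathcal F^\perp$ stable under $H$. So $H$ acts on $\bigwedge^d\mathcal F$ by a character. The generic fibre of $H$ is $\mathrm{SL}_2^e$, which has no nontrivial characters and therefore fixes $W$. Since $H$ is flat, it fixes $W_\Lambda$. This proves the first claim.

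Over $k$, the group $H$ is the product of its lower unipotent, diagonal and upper unipotent subgroups. The unipotent elements are commutators with $\mathrm{diag}(\lambda,\lambda^{-1})$, where $\lambda\in k^\times$ and $\lambda^2\ne1$. So the character is trivial on them.

The element $\mathrm{diag}(a,a^{-1})$ acts on $\bigwedge(\Lambda\otimes k)$ as $\bigwedge a$ times a character $a(0)^j$. The weights of $S$ are symmetric about $0$, so $j=-ge$. It therefore acts on $\bigwedge^d\mathcal F$ by $\det(a|\mathcal F)\,a(0)^{-ge}$. This equals $1$ by the Kottwitz condition. ∎

### 5.2. A null cone

We now work over $k$. Put $\mathfrak p=\mathrm{Hom}(N',N'')$ and $\phi_0=\mathrm{diag}(1,t)\in\mathfrak p$. For $\phi\in\mathfrak p$, let $\chi(\phi)$ be the Pfaffian of the alternating form $z\langle x,y\rangle-\langle\phi x,\phi y\rangle$, normalised to be monic of degree $e$ in $z$. Its square is the characteristic polynomial of $\phi^*\phi$. Let $\mathcal N$ be the scheme $\chi^{-1}(z^e)$.

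**Lemma 5.2.** *The scheme $\mathcal N$ is a complete intersection of codimension $e$. The orbit of $\phi_0$ is an open subscheme isomorphic to $\Gamma/H$. Its complement has codimension at least $3$ in $\mathcal N$.*

*Proof.* We have $\phi_0^*\phi_0=t$ and $\phi_0\phi_0^*=t$. So an $R$-point of the stabiliser is a pair of elements of $\mathrm{SL}_2(R[t]/t^e)$ intertwined by $\phi_0$. Comparing entries and determinants shows that the stabiliser is $H$.

Replacing $t^e$ by a varying monic polynomial in the construction of $(N',N'',\phi_0)$ gives a local section of $\chi$ through $\phi_0$. So $\chi$ is smooth at $\phi_0$.

Every $\phi\in\mathcal N$ has corank at least $1$. Suppose the corank is $1$, and let $t$ act by $\phi^*\phi$ on $N'$ and by $\phi\phi^*$ on $N''$. Then $\langle v,t^jv\rangle=0$ for all $v$ and $j$, so the Jordan blocks of $t$ come in equal pairs. There are at most two blocks on each space.

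Hence both spaces are free of rank $2$ over $k[t]/t^e$. In symplectic bases, $\det\phi=t$ and $\phi$ has a unit entry. Row and column operations then take $\phi$ to $\phi_0$. Thus the orbit of $\phi_0$ is the corank $1$ locus of $\mathcal N$. It is open in $\mathcal N$ and smooth of codimension $e$ in $\mathfrak p$.

For the complement we use the following claim.

> If $\dim J=m$, the pairs $(\alpha,\beta)\in\bigwedge^2J^*\times\bigwedge^2J$ with $\beta\alpha$ nilpotent have codimension at least $\lfloor m/2\rfloor$.

We argue by induction. For $m>0$ one member of such a pair is degenerate. By symmetry, say $\alpha$ has corank $j\ge1$. This condition has codimension $j(j-1)/2$, and $m-j$ is even. Given $\alpha$, nilpotence is a condition on the image of $\beta$ in $\bigwedge^2(J/\ker\alpha)$. All nondegenerate alternating forms are equivalent, so by induction this condition has codimension at least $(m-j)/2$. The sum of the two codimensions is at least $(m-1)/2$, which proves the claim.

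The maps $\phi$ of corank $c$ have codimension $c^2$ in $\mathfrak p$. To compute the codimension of $\mathcal N$ inside this locus, we may fix $\phi$ and vary the two symplectic forms instead. Put $J=\mathrm{im}\,\phi$. The form on $N''$ and the inverse of the form on $N'$ give a pair $(\alpha,\beta)$ on $J$, through surjective linear maps. Moreover, $\phi^*\phi$ is nilpotent exactly when $\beta\alpha$ is.

So the corank $c$ part of $\mathcal N$ has codimension at least $c^2+\lfloor(2e-c)/2\rfloor$ in $\mathfrak p$. For $c\ge2$ this is at least $e+3$. Since $\mathcal N$ is defined by $e$ equations, the lemma follows. ∎

### 5.3. The invariants are spanned by points

We use standard facts on good filtrations ([Ja03, II.4], [Do94]).

* Tensor products preserve good filtrations, and so does restriction from GL to Sp.
* Modules with a good filtration have no higher cohomology.
* A module with a finite left resolution by such modules has a good filtration.
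* The kernel of a surjection between such modules has a good filtration if all highest weight vectors lift.

**Lemma 5.3.** *The space $S^H_k$ is spanned by the lines $\bigwedge^d\mathcal F$ with $\mathcal F\in Z(k)$.*

*Proof.* **Step 1: extension to $\mathfrak p$.** Let $v\in S^H$. It defines an equivariant map $\Gamma/H\to S$. Since $\mathcal N$ is Cohen–Macaulay, Lemma 5.2 shows that this map extends to $\mathcal N$.

The ring $k[\mathfrak p]$ has a good filtration, and the ideal of $\mathcal N$ is generated by a regular sequence of invariants. The Koszul complex shows that this ideal has a good filtration. The module $S$ also has one. Hence our map extends to an element of $(S\otimes k[\mathfrak p])^\Gamma$ whose value at $\phi_0$ is $v$.

**Step 2: products of minors.** Regard $\phi$ as a $2$-form on $N'\oplus N''$. Let $\varepsilon_\phi\in\bigwedge(N'\oplus N'')^*$ be the sum of its divided powers. This is a pure spinor whose coordinates are, up to sign, the minors of $\phi$. For $m\ge j$, pairing with $\varepsilon_\phi^{\otimes m}$ gives a surjection
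$$\textstyle\bigoplus_{j_1+\dots+j_m=j}\ \bigotimes_i\left(\bigwedge^{j_i}N'\otimes\bigwedge^{j_i}N''\right)\longrightarrow k[\mathfrak p]_j .$$
The highest weight vectors for $\mathrm{GL}(N')\times \mathrm{GL}(N'')$ in the target are products of corner minors, and these lift. So the kernel has a good filtration for that group, and hence for $\Gamma$.

It follows that, for large $m$, the vector $v$ is the contraction with $\varepsilon_{\phi_0}^{\otimes m}$ of a $\Gamma$-invariant in
$$\textstyle\bigwedge(N'\otimes k^{g'+m})\otimes\bigwedge(N''\otimes k^{g''+m}).$$

**Step 3: Howe duality.** In every characteristic, the $\mathrm{Sp}(N)$-endomorphisms of $\bigwedge(N\otimes k^l)$ are spanned by the commuting group $\mathrm{Sp}_{2l}(k)$, acting through the spin representation [AR96]. The line spanned by $1$ is an $\mathrm{Sp}(N)$-direct summand. So the invariants are spanned by the orbit $\mathrm{Sp}_{2l}(k)\cdot1$, which consists of pure spinors.

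Contracting a pure spinor against a pure spinor on a tensor factor gives a pure spinor or zero. Also, $\varepsilon_{\phi_0}$ is $H$-invariant. Therefore $v$ is a linear combination of $H$-invariant pure spinors in $S$.

**Step 4: invariant pure spinors are points.** The annihilator of such a spinor is an $H$-stable maximal isotropic subspace of $(\Lambda\oplus\Lambda^\vee)\otimes k$. Stability under $\mathrm{diag}(\lambda,\lambda^{-1})$ shows that it has the form $\mathcal F\oplus\mathcal F^\perp$. Invariance of the spinor gives $\dim\mathcal F=ge$. The remaining diagonal elements show that $\mathcal F$ is $t$-stable. The two unipotent subgroups give compatibility with the maps $\Lambda\to\Lambda^\vee$ and $\pi:\Lambda^\vee\to\Lambda$. So $\mathcal F\in Z(k)$. ∎

### 5.4. Conclusion

Lemmas 5.1 and 5.3, together with (5) and (1), give
$$W_\Lambda\otimes k\subset S^H_k\subset\mathrm{span}(\mathcal A_\Lambda)\subset W_\Lambda\otimes k.$$
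So these spaces are equal. By (2), every section of $\mathcal D$ on $\mathcal A_\Lambda$ is then a Plücker section.

This holds for every degree $e$. By (5), any Schubert variety in the orbit of $\Lambda^\flat$ is contained in $t^{-e/2}\mathcal A_\Lambda$ for large even $e$. Its sections extend to that union by (F1). This proves Proposition 3.1 in case C and completes the proof of Theorem A.

*Proof of Theorem B.* We have shown that $S_k^H=W_\Lambda\otimes k$. By Lemma 5.1, the Cartan condition therefore holds on all of $M_k^{\rm naive}$, for every chain. So $M_k^{\rm naive}=M^{\rm Car}_k=M_k^{\rm loc}$, and Lemma 2.1 applies. No step in case C restricted $p$. ∎

## 6. Proof of Theorem C

After an unramified base change we are in case U with $e=2$ and $d=n$. Write $\Pi$ for the operator $\pi\otimes1$, and $\pi$ for the scalar in $O$. Let $V_{\pm\pi}$ be the eigenspaces of $\Pi$, and put
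$$\textstyle W^{r,s}=\bigwedge^rV_{-\pi}\otimes\bigwedge^sV_\pi,\qquad W^{r,s}_\Lambda=W^{r,s}\cap\bigwedge^n(\Lambda\otimes O).$$

For $r\ne s$, the *wedge condition* says that $\bigwedge^{s+1}(\Pi+\pi)$ and $\bigwedge^{r+1}(\Pi-\pi)$ vanish on $\mathcal F_\Lambda$. For $r=s$ nothing is imposed. The *strengthened spin model* adds the analogue of the Cartan condition in which $W$ is replaced by the Hodge star eigenspace of $W^{r,s}$ containing $W$.

Choose an $O_F$-basis $x_1,\dots,x_n$ of $\Lambda$, and put $y_j=\Pi x_j$.

**Lemma 6.1.** *Let $R$ be a $k$-algebra, and let $\mathcal F\subset\Lambda\otimes R$ be a $\Pi$-stable summand of rank $n$. If $\mathcal F$ satisfies the Kottwitz and wedge conditions, then $\bigwedge^n\mathcal F\subset W^{r,s}_\Lambda\otimes R$.*

*Proof.* Let $\Xi\subset\bigwedge^n(\Lambda\otimes k)$ consist of the vectors that are fixed by the group $\{1+c\Pi\}$ and have degree at most $s$ in the $x_j$.

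As an $\mathrm{SL}_2$-module, $\bigwedge^n(k^n\otimes k^2)$ is a direct sum of tensor powers of $k^2$, so it has a good filtration. The space $\Xi$ is the span of its highest weight vectors of weight at least $n-2s$. Its dimension is therefore that of the weight space of weight $n-2s$, namely $\binom ns^2=\dim W^{r,s}$.

The operator $1+c\Pi$ acts on $W^{r,s}$ by $(1-c\pi)^r(1+c\pi)^s$, which reduces to $1$. Also, $V_{-\pi}$ is spanned by the $y_j-\pi x_j$. In the integral basis $\{x_j,\ y_j-\pi x_j\}$, elements of $W^{r,s}$ thus have degree at most $s$ in the $x_j$. So $W_\Lambda^{r,s}\otimes k\subset\Xi$, and equality follows from the dimensions.

The Kottwitz condition makes $\bigwedge^n\mathcal F$ invariant under $1+c\Pi$. The coordinates of its component of degree $j$ in the $x$'s lie in the ideal of $j\times j$ minors of $\Pi|\mathcal F$. For $j>s$ they vanish by the wedge condition. If $r=s$ they vanish automatically, since highest weights are nonnegative. ∎

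*Proof of Theorem C(1).* Take the $x_j$ orthonormal. Then $\psi$ is a perfect alternating form, and the planes $\langle x_j,y_j\rangle$ are mutually orthogonal. Put $A=\langle1,x\wedge y\rangle$ and $B=\langle x,y\rangle$. We have
$$\textstyle\bigwedge(\Lambda\otimes O)=\bigoplus_{J\subset\{1,\dots,n\}}A^{\otimes J}\otimes B^{\otimes J^c}.$$
The Lefschetz group $\mathrm{SL}_2$ of $\psi$ acts on $A$ by the standard representation and trivially on $B$. The derivation $\Pi$ acts only on the factors $B$.

Let $B_J\subset B^{\otimes J^c}$ be the eigenlattice of $\Pi$ for the eigenvalue $(s-r)\pi$. Let a subscript $0$ denote Lefschetz weight zero. Since $W$ is the primitive part of $W^{r,s}$,
$$W^{r,s}_\Lambda=\bigoplus_J(A^{\otimes J})_0\otimes B_J,\qquad W_\Lambda=\bigoplus_J(A^{\otimes J})^{\mathrm{SL}_2}\otimes B_J .$$
The module $A^{\otimes J}$ has a good filtration, so its invariants commute with reduction to $k$. Hence $W_\Lambda\otimes k$ is the space of Lefschetz invariants in $W_\Lambda^{r,s}\otimes k$.

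Let $\mathcal F$ be an $R$-point of the special fibre of the wedge model. It is Lagrangian, so $\bigwedge^n\mathcal F$ is Lefschetz invariant. By Lemma 6.1, it satisfies the Cartan condition. Theorem A and Lemma 2.1 finish the proof. ∎

*Proof of Theorem C(2).* Let $\Lambda$ be $\pi$-modular. Then $\Lambda\otimes O$ has a perfect symmetric form, and the duality condition says that $\mathcal F$ is Lagrangian. We may choose the basis so that, over $k$, the spans of the $x_j$ and of the $y_j$ are isotropic and are paired by the standard alternating matrix $J$.

For an $n\times n$ matrix $\xi$ over a $k$-algebra $R$, put
$$\mathcal F_\xi=\{y(v)+x(\xi v):v\in R^n\}.$$
This is Lagrangian exactly when $J\xi$ is alternating. It is $\Pi$-stable exactly when $\xi^2=0$, and then $\Pi$ acts on it by $\xi$.

Since $n/2\ge s+2$, there is a square-zero matrix $C$ over $k$ of size $n/2$ and rank $s/2+1$. Take
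$$R=k[\epsilon]/(\epsilon^{s+1}),\qquad\xi=\epsilon\,\mathrm{diag}(C,C^t).$$
Then $J\xi$ is alternating, $\xi^2=0$, the characteristic polynomial of $\xi$ is $z^n$, and $\bigwedge^{s+1}\xi=0$. By Lemma 6.1, $\bigwedge^n\mathcal F_\xi\subset W^{r,s}_\Lambda\otimes R$.

The point $t^{\bar\mu}\Lambda^\flat$ of $M^{\rm loc}_k$ has exponents $(2^{(s)},1^{(n-2s)},0^{(s)})$. It meets $\mathcal F_0$ in codimension $s$, which is even. So $\mathcal F_0$, and hence $\mathcal F_\xi$, lies in the same family of Lagrangians as $X$.

The Hodge star preserves $W_\Lambda^{r,s}$. As $p$ is odd, this lattice is the direct sum of its two eigenlattices. Therefore $\mathcal F_\xi$ satisfies the strengthened spin condition.

On this chart, every $k$-point of $M^{\rm loc}$ has $\mathrm{rank}\,\xi\le s$. Since $M_k^{\rm loc}$ is reduced, all Pfaffians of $J\xi$ of size $s+2$ vanish on it. At our point, one of them is a nonzero multiple of $\epsilon^{s/2+1}$. This is nonzero in $R$, because $s\ge2$.

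So $\mathcal F_\xi\notin M^{\rm loc}(R)$. The strengthened spin model has generic fibre $X$ but is strictly larger than $M^{\rm loc}$. It is therefore not flat. ∎
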